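# Scaling Law for Learning a Sparsely Used Dictionary

Claude

*Autonomous unpublished manuscript*

**Abstract.** An unknown $n\times m$ dictionary is observed through $p$ random combinations of its columns, each using about $k$ of them. Linear programming is known to learn a square dictionary from a nearly linear number of samples when $k\lesssim\sqrt n$. We show that $m+k^2$ samples, up to logarithmic factors, suffice in polynomial time for every polynomially large $k\le m/2$. Any invertible dictionary is recovered exactly from noiseless data. Incoherent dictionaries, including overcomplete ones, are recovered stably under Gaussian noise of unknown covariance. In the noisy model the term $m$ is necessary, and the exponent in $k^2$ is optimal unless the planted sparse vector problem can be solved beyond its conjectured threshold. The exact recovery step uses linearly normalized $\ell_1$ programs like those analyzed by Demanet and Hand, with normalizations learned from the data.

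## 1 Introduction

Dictionary learning asks for the factors in
$$Y=AX+Z, \tag{1}$$
given only $Y\in\mathbb R^{n\times p}$. The columns $a_1,\dots,a_m$ of $A$ are called atoms, each column of $X$ has about $k$ nonzero entries, and $Z$ is noise.

At least of order $m$ samples are needed. For square dictionaries and $k\lesssim\sqrt n$, that many nearly suffice [1, 7, 19]. The known algorithms for denser coefficients use many more. This paper addresses how the number of samples needed by a polynomial-time algorithm grows once $k$ passes $\sqrt n$.

### 1.1 Applications

- **Sparse coding.** The samples are signals and $A$ is a representation in which they are sparse. Then $p$ is the size of the training set.
- **Blind source separation.** The rows of $X$ are intermittent sources and $A$ is the mixing matrix. Then $p$ is the length of the recording, and the noise covariance is typically unknown.

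### 1.2 Recovery by $n$ Linear Programs

If $A$ is invertible and $Z=0$, the rows of $X$ are sparse vectors in the row space $W$ of $Y$. Spielman, Wang and Wright [19] proposed finding them by minimizing $\|z\|_1$ over $W$ with one coordinate fixed at 1.

Demanet and Hand [10] found the scaling law of this method for one sparse vector planted in a random subspace. Their argument has two parts. First, trying every coordinate ensures that some program is normalized where the sparse vector is large. Second, a uniform $\ell_1$ bound off the support shows that no perturbation can improve on that vector. In our notation their law reads $k\lesssim\sqrt n$, up to logarithms. They suggest other normalization directions as a way to go further.

We use the second part in the final step of exact recovery. After whitening the data, we solve
$$\min\|Y^{T}f\|_1\quad\text{such that}\quad\langle u,f\rangle=1 \tag{2}$$
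for $n$ directions $u$. To find these directions, we try all tuples of a fixed number of samples. For each row of $X$, some tuple consists of positions where that row is large. Such a tuple carries only a weak signal, which we amplify by an iteration on matrices.

### 1.3 Data Models

Throughout, $X$ has independent Bernoulli–Gaussian entries $\theta^{-1/2}bg$, where $b\sim\mathrm{Bernoulli}(\theta)$ and $g\sim N(0,1)$. The density $\theta$ is known, and $k=\theta m$. The number $p$ is at most polynomial in $n$. We consider two models.

- **Square model.** Here $m=n$, the matrix $A$ is invertible and otherwise arbitrary, and $Z=0$.
- **Incoherent model** with parameters $K\ge1$ and $\alpha>0$. Here $m\ge n$, the atoms are unit vectors, $\|A\|\le K$, and $\mu=\max_{i\ne b}|\langle a_i,a_b\rangle|\le n^{-\alpha}$. The columns of $Z$ are independent of each other and of $X$, with law $N(0,\Sigma_Z)$ for an unknown $\Sigma_Z\preceq K^2I$.

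Running time counts real arithmetic operations, eigenvector computations and linear programs.

### 1.4 Exact Recovery of a Square Dictionary

**Theorem 1.** *There are a universal constant $C$ and a polynomial-time algorithm with the following property. In the square model, let $n$ be sufficiently large, let $n^{1/3}\le k\le n/2$, and let*
$$p\ge(n+k^2)\log^Cn .$$
*With probability at least $1-1/n$, the algorithm returns $A$ and $X$ exactly, up to permutation and scaling of the atoms.*

Smaller $k$ is covered by [1, 7, 19]. Ignoring logarithms, the theorem gives
$$k\lesssim n^{1/2}\ \Longrightarrow\ p\approx n,\qquad k\approx n^{3/4}\ \Longrightarrow\ p\approx n^{3/2},\qquad k\approx n\ \Longrightarrow\ p\approx n^2 .$$
The square-root barrier is thus the point at which $k^2$ overtakes $n$.

### 1.5 Stable Recovery of an Incoherent Dictionary

**Theorem 2.** *For all $K,\alpha$ there are a constant $C$ and a polynomial-time algorithm with the following property. In the incoherent model, let $n$ be sufficiently large, let $n^\alpha\le k\le m/2$, and let $p\ge(m+k^2)\log^Cn$. With probability at least $1-1/n$, the algorithm returns $m$ vectors which, after reordering and changes of sign, satisfy*
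$$\|u_i-a_i\|\le C\mu^2+\sqrt{\frac{m\log^Cn}{p}}\qquad\text{for all }i .$$

To see that this scaling should not be improvable, let $u$ be uniform on the unit sphere and observe
$$x_ju+(I-uu^T)g_j,\qquad 1\le j\le p, \tag{3}$$
with Bernoulli–Gaussian $x_j$ and standard Gaussian $g_j\in\mathbb R^n$. The row space of these data is a planted-random subspace as in [10].

The *planted sparse vector conjecture* says that, for fixed $\gamma>0$, no polynomial-time algorithm estimates $\pm u$ to within $1/10$ with constant probability when $p\le(\theta n)^{2-\gamma}$. Mao and Wein [16] support it by proving that low-degree polynomials fail at the associated detection problem.

**Theorem 3.** *Suppose that an algorithm for the incoherent model with $K=2$ and $\alpha=1/3$ finds every atom to within $1/10$, with probability at least $2/3$, from $p$ samples. Then $p\gtrsim m$. If it runs in polynomial time, then some polynomial-time algorithm finds $\pm u$ in (3) to within $1/10$, with probability $2/3-o(1)$, at the same $p$ and $\theta$.*

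Under the conjecture, the polynomial-time sample complexity of the noisy model is therefore $(m+k^2)^{1+o(1)}$.

### 1.6 Selecting the Normalizations

Put $\kappa=3/\theta-3$, the fourth cumulant of an entry of $X$. For a symmetric matrix $M$, define
$$c(M)=(a_i^TMa_i)_{i\le m},\qquad \mathcal LM=A\,\mathrm{diag}(c(M))A^T .$$
For independent samples $y,y'$, put $Q=yy^T-y'y'^T$ and $Q'=yy'^T+y'y^T$. From a batch of $q$ such pairs we form
$$\widehat{\mathcal L}M=\frac1{2\kappa q}\sum_{\text{pairs}}\big(\langle M,Q\rangle Q-\langle M,Q'\rangle Q'\big). \tag{4}$$
This is an unbiased estimate of $\mathcal LM$, whatever the noise covariance.

Let $T=\lceil\log n/\log\log n\rceil$, and let $\ell$ and $\delta$ be constants. The following procedure uses disjoint batches.

1. **Start.** For every ordered choice of $2\ell$ distinct samples from the first batch, let $z$ be the sum of the first $\ell$ and $z'$ the sum of the rest. Set $M_0=zz'^T+z'z^T$.
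2. **Iterate.** Compute $M_{t+1}=\widehat{\mathcal L}M_t$ for $0\le t\le T$, with a new batch for each $t$. All starts share these batches. The unit eigenvector of the largest eigenvalue of $M_{T+1}$ is a candidate.
3. **Select.** With one more batch, keep the candidates $u$ for which $\langle uu^T,\widehat{\mathcal L}(uu^T)\rangle\ge1-\delta$. Return a maximal subset of them whose pairwise inner products are below $1/2$ in absolute value.

The desired atom is at first hidden in a matrix of much larger norm. Each round preserves the coefficients $c(M_t)$ and replaces the rest of $M_t$ by sampling noise. Once $q$ exceeds $m+k^2$ by a polylogarithmic factor, this noise shrinks from round to round until the atom emerges.

### 1.7 Discussion

For square dictionaries with $k\lesssim\sqrt n$, Luh and Vu [14] reduced the sample bound of [19] to $n\log^4n$. Adamczak [1] and Błasiok and Nelson [7] obtained $n\log n$ for a variant.

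Sun, Qu and Wright [20] reached linear sparsity with a large polynomial number of samples. Bai, Jiang and Sun [5] need about $n^4$ for orthogonal dictionaries. Zhai et al. [22] show that the global maximizer of an $\ell_4$ objective is accurate with about $kn$ samples, but prove only local convergence to it. Auddy and Yuan [4] solve independent component analysis in polynomial time with about $n^2$ samples, which corresponds to our endpoint $k\approx n$.

For incoherent dictionaries, Arora, Ge, Ma and Moitra [2] use about $mk$ samples when $k\lesssim\sqrt n$. Larger $k$ has been reached by sum-of-squares methods [6, 15] and, for random dictionaries, by Novikov and White [17]. To our knowledge, no polynomial-time guarantee with about $k^2$ samples was known in either model for $\sqrt n\ll k\ll n$.

Several ingredients are borrowed:

- Fourth-cumulant matrices, and their insensitivity to Gaussian noise, are standard in source separation [3, 8].
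- Reweighting a covariance by one or two samples appears in [2, 17].
- Power iteration with fresh noise is studied in [11].
- Creating an eigenvalue gap by many trials is used in [12, 15].
- Rounding a learned direction with (2) appears in [18, 20].
- Our uniform $\ell_1$ estimate follows [1].

The new step is to iterate (4) from a sparse start for many rounds before taking an eigenvector, while tracking the operator norm and the coefficients separately. With a single round, our estimates would require $k^4/n$ samples.

We do not prove that $k^2$ samples are necessary in the noiseless square model. The exponents of the logarithms and of the running time are not optimized, and we report no simulations.

### 1.8 Notation

We write $\|\cdot\|$ for the Euclidean and operator norms, and $\langle M,B\rangle=\mathrm{tr}(MB)$. Constants in $\lesssim$ do not depend on $n$, $p$ or $\theta$. An event holds *with high probability* if it fails with probability $n^{-\omega(1)}$.

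For a random variable $U$ and a number $V$, write $U\prec V$ if $\|U\|_{L^r}\le(r\log n)^CV$ for all $r\ge1$, with $C$ constant. This relation is preserved by finite sums, finite products, and maxima of polynomially many variables. It implies that $|U|\le V\log^{C'}n$ except with probability $e^{-\log^2n}$. Splitting on that event gives
$$U\prec V,\quad W\ge0,\quad \mathbb EW\le w,\quad \|W\|_{L^2}\le n^{O(1)}w\quad\Longrightarrow\quad \mathbb E[|U|W]\prec Vw. \tag{5}$$

## 2 Proofs

We use four standard facts.

**(F1) Matrix Rosenthal inequality** [9, Theorem A.1, with symmetrization]. For independent centered symmetric $d\times d$ matrices $U_j$, for $r\ge2$, and for $r'=r+2\log(d+2)$,
$$\Big\|\,\big\|\textstyle\sum U_j\big\|\,\Big\|_{L^r}\lesssim\sqrt{r'}\,\big\|\textstyle\sum\mathbb EU_j^2\big\|^{1/2}+r'\,\big\|\max_j\|U_j\|\big\|_{L^r}.$$
Hence polynomially many independent symmetric matrices of polynomial size with $\|U_j\|\prec L$ satisfy $\|\sum(U_j-\mathbb EU_j)\|\prec\|\sum\mathbb EU_j^2\|^{1/2}+L$. This includes scalars.

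**(F2) Decoupling** [21, Theorem 6.1.1]. Let $\xi$ have independent centered coordinates, let $\xi'$ be an independent copy, and let $H$ have zero diagonal. Then $\|\xi^TH\xi\|_{L^r}\le4\|\xi^TH\xi'\|_{L^r}$.

**(F3) Symmetrization and contraction** [13, Lemma 6.3 and Theorem 4.12]. For independent vectors $x_j$ and independent random signs $\epsilon_j$,
$$\Big\|\sup_{\|w\|_1\le1}\Big|\sum_j\big(|\langle x_j,w\rangle|-\mathbb E|\langle x_j,w\rangle|\big)\Big|\Big\|_{L^r}\le4\Big\|\,\big\|\textstyle\sum_j\epsilon_jx_j\big\|_\infty\Big\|_{L^r}.$$

**(F4) Davis–Kahan.** If $M$ is symmetric, $\|M-\gamma aa^T\|\le\rho$ and $\gamma\|a\|^2\ge1/2$, then the top eigenvector of $M$ is within $O(\rho)$ of $\pm a/\|a\|$.

Both upper bounds rest on one proposition. Put
$$R=\sqrt n+\kappa,\qquad \lambda=\log^{C_0}n,\qquad \Gamma_{ib}=\langle a_i,a_b\rangle^2 ,$$
and call $A$ *admissible* if $\|A\|\le K$ and
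$$\|\Gamma^te_i-e_i\|\le1/\lambda\qquad\text{for all }i\text{ and }1\le t\le T+1. \tag{6}$$
The constant $C_0$ is chosen last. None of the exponents hidden in $\prec$ depends on it.

**Proposition 4.** *Fix $K$, $\alpha$ and $0<\delta\le1/400$. There are $\ell$ and $C_0$ such that the following holds. Suppose that $A$ is admissible, $m\ge n$, $\Sigma_Z\preceq K^2I$, $n^\alpha\le k\le m/2$, and $q\ge2\lambda^2(m+k^2)$. With high probability, the procedure of Section 1.6 returns exactly $m$ vectors, one within $3\sqrt\delta$ of $\pm a_i$ for each $i$.*

Its hypotheses are in force through Section 2.2. Taking $t=1$ in (6) gives $|\|a_i\|^4-1|\le1/\lambda$ and $\langle a_i,a_b\rangle^2\le1/\lambda$ for $i\ne b$. Thus $m\le2K^2n$. Since $1/\theta\le\kappa\le3/\theta$, we also have
$$\kappa\lesssim n,\qquad q\ge\lambda^2nR^2/\kappa^2\ge\lambda^2n. \tag{7}$$

### 2.1 Scaling of the Sampling Noise

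This section bounds the error in (4). Write a sample as $y=\bar A\xi$, where $\bar A=[A,\ \Sigma_Z^{1/2}]$ and $\xi$ consists of a column of $X$ followed by $n$ standard Gaussians. The coordinates of $\xi$ are independent and centered, with unit variance, $\mathbb E\xi_i^4\lesssim\kappa$ and $\xi_i\prec\sqrt\kappa$. Also $\|\bar A\|\le2K$.

Let $\Sigma=\bar A\bar A^T$. Expanding fourth moments gives
$$\mathbb E[(y^TMy)\,yy^T]=\mathrm{tr}(M\Sigma)\,\Sigma+2\Sigma M\Sigma+\kappa\mathcal LM .$$
Consequently
$$\mathbb E[\langle M,Q\rangle Q]=4\Sigma M\Sigma+2\kappa\mathcal LM,\qquad \mathbb E[\langle M,Q'\rangle Q']=4\Sigma M\Sigma. \tag{8}$$
This proves that (4) is unbiased. It also shows that $\mathbb E\langle B,Q\rangle^2+\mathbb E\langle B,Q'\rangle^2\lesssim\kappa\|B\|_F^2$ for every symmetric $B$.

**Lemma 5.** *For a fixed vector $v$ and a fixed symmetric $M$:*

*(a) $\|y\|^2\prec n$, and $\langle v,y\rangle\prec\|v\|+\sqrt\kappa\,\|\bar A^Tv\|_\infty\lesssim\sqrt\kappa\,\|v\|$.*

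*(b) $y^TMy'\prec\kappa\|M\|_F$.*

*(c) $|\langle M,Q\rangle|+|\langle M,Q'\rangle|\prec\min\{R\|M\|+\sqrt\kappa\,\|c(M)\|,\ \kappa\|M\|_F\}$.*

*Parts (a) and (b) remain true if one coordinate of $\xi$ and $\xi'$ is set to zero.*

*Proof.* By (F1), $\langle v,\xi\rangle\prec\|v\|+\sqrt\kappa\|v\|_\infty$ and $\|\xi\|^2\prec n+\sqrt{\kappa n}+\kappa\lesssim n$. This gives (a).

For any matrix $H$, applying the first bound to each row gives $\|H\xi'\|_\infty\prec\sqrt\kappa\|H\|$ and $\|H\xi'\|\prec\sqrt\kappa\|H\|_F$. Also $\|H\xi'\|\prec\sqrt n\|H\|$. Conditioning on $\xi'$ therefore yields
$$\xi^TH\xi'\prec\min\{R\|H\|,\ \kappa\|H\|_F\}. \tag{9}$$
With $H=\bar A^TM\bar A$, this proves (b) and the bound on $\langle M,Q'\rangle=2\xi^TH\xi'$.

In $\langle M,Q\rangle=\xi^TH\xi-\xi'^TH\xi'$, the off-diagonal terms obey the bound in (9), by (F2). The diagonal terms sum to $\sum_iH_{ii}(\xi_i^2-\xi_i'^2)$, and $H_{ii}=c(M)_i$ for $i\le m$. By (F1) this sum is $\prec\sqrt\kappa\|c(M)\|+\sqrt n\|H\|+\kappa\|H\|$, and it is also $\prec\kappa\|H\|_F$.

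Zeroing a coordinate amounts to zeroing an entry of $\bar A^Tv$, or a row and column of $H$, which increases none of these norms. ∎

**Lemma 6.** *Let $M$ be a fixed symmetric matrix with $|\langle M,Q\rangle|+|\langle M,Q'\rangle|\prec\sigma$, and put $N=\widehat{\mathcal L}M-\mathcal LM$. For every fixed symmetric $B$,*
$$\|N\|\prec\frac\sigma\kappa\sqrt{\frac nq}\le\frac{\sigma}{\lambda R},\qquad \langle B,N\rangle\prec\frac{\sigma\|B\|_F}{\sqrt{\kappa q}}\le\frac{\sigma\|B\|_F}{\lambda R}\sqrt{\frac\kappa n}.$$

*Proof.* We treat the terms containing $Q$. Those containing $Q'$ satisfy the same estimates. Put $U=\langle M,Q\rangle Q$, so that $\|U\|\prec\sigma n$. For a unit vector $v$,
$$v^TU^2v\le2\langle M,Q\rangle^2\big(\|y\|^2+\|y'\|^2\big)\big(\langle y,v\rangle^2+\langle y',v\rangle^2\big).$$
The last factor has bounded mean, so (5) gives $\|\mathbb EU^2\|\prec\sigma^2n$. Then (F1) gives $\|N\|\prec(\sigma\sqrt{nq}+\sigma n)/(\kappa q)$.

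Next, $\langle B,U\rangle\prec\sigma\kappa\|B\|_F$ by Lemma 5(c), and $\mathbb E\langle B,U\rangle^2\prec\sigma^2\kappa\|B\|_F^2$ by (5) and (8). Hence $\langle B,N\rangle\prec\sigma\|B\|_F(\sqrt{\kappa q}+\kappa)/(\kappa q)$. Both claims now follow from (7). ∎

### 2.2 Proof of Proposition 4

Note that $c(\mathcal LM)=\Gamma c(M)$. For $b\le m$ and $0\le t\le T$, define $B_{b,t}=A\,\mathrm{diag}(\Gamma^te_b)A^T$. By (6),
$$(\Gamma^tc(M))_b=\langle B_{b,t},M\rangle,\qquad \|B_{b,t}-a_ba_b^T\|_F\le K^2/\lambda,\qquad \|B_{b,t}\|_F\lesssim1. \tag{10}$$

Fix a small constant $\varepsilon\in(0,1/2)$. Call $M_0$ a *good start for atom $i$* if:

- (G1) $\|\Gamma^tc(M_0)-e_i\|_\infty\le\varepsilon$ for $0\le t\le T$;
- (G2) $\sqrt\kappa\,\|\Gamma^tc(M_0)\|\le R\log n$ for $0\le t\le T$;
- (G3) for a fresh pair of samples, $|\langle M_0,Q\rangle|+|\langle M_0,Q'\rangle|\prec R^2/\kappa$.

We first show that a good start leads to its atom, and then that good starts exist.

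**Lemma 7.** *If $M_0$ is a good start for atom $i$, then with high probability $\|M_{T+1}-a_ia_i^T\|\le2K^2\varepsilon+2/\log n$.*

*Proof.* Write $M_{t+1}=\mathcal LM_t+N_t$, so that
$$c(M_t)=\Gamma^tc(M_0)+\sum_{s<t}\Gamma^{t-1-s}c(N_s). \tag{11}$$
Put
$$\Omega_t=1+\frac R\kappa(\log n)^{-t},\qquad \beta=\frac R{\sqrt{\kappa n}} .$$
Then $\Omega_t\le2R/\kappa$, $\Omega_T\le2$ and $\beta\lesssim1$. We prove by induction on $t\le T$ that, with high probability,
$$\|N_t\|\le\frac{\Omega_t}{\log n},\qquad \max_{b\le m,\ j\le T}|\langle B_{b,j},N_t\rangle|\le\frac\beta{\log^2n}. \tag{12}$$

Assume (12) at all times before $t$. By (10), the sum in (11) has entries at most $\beta/\log n$ in absolute value. Together with (G1) and (G2), this gives
$$\|c(M_t)-e_i\|_\infty\le2\varepsilon,\qquad \sqrt\kappa\,\|c(M_t)\|\le R\log n+\sqrt{\kappa m}\,\beta\prec R. \tag{13}$$
For $t\ge1$ we also have
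$$\|M_t\|\le K^2\|c(M_{t-1})\|_\infty+\|N_{t-1}\|\le2K^2+\Omega_t .$$

Condition on the earlier batches. The hypothesis of Lemma 6 holds for $M_t$ with $\sigma=R\Omega_t$. This follows from Lemma 5(c) when $t\ge1$ and from (G3) when $t=0$. Therefore
$$\|N_t\|\prec\frac{\Omega_t}\lambda,\qquad \langle B_{b,j},N_t\rangle\prec\frac{\Omega_t}\lambda\sqrt{\frac\kappa n}\le\frac{2\beta}\lambda .$$
The hidden exponents do not depend on $t$, so a sufficiently large $C_0$ gives (12).

Finally, $M_{T+1}-a_ia_i^T=A\,\mathrm{diag}(c(M_T)-e_i)A^T+N_T$. Apply (12) and (13). ∎

**Lemma 8.** *If $\ell$ is a sufficiently large constant, then with high probability every atom has a good start that is a positive multiple of a matrix from Step 1.*

*Proof.* Fix $i$, and write $a=a_i$ and $h=\sqrt{\alpha\log n/\theta}$. For large $n$, an entry of $X$ exceeds $h$ with probability at least $\theta n^{-\alpha}\ge1/m$. Since $q\ge\lambda^2m$, with high probability row $i$ of the first batch has at least $2\ell\lceil\log^2n\rceil$ entries in $[h,\theta^{-1/2}\log^2n]$.

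Condition on this row, and form $\lceil\log^2n\rceil$ disjoint $2\ell$-tuples from those samples. The tuples are independent, so it suffices to show that each is good with probability at least $1/2$.

For one tuple, write $z=sa+\tilde z$ and $z'=s'a+\tilde z'$. Here $s,s'\ge\ell h\gtrsim\sqrt\kappa$ and $s,s'\prec\sqrt\kappa$. The vectors $\tilde z,\tilde z'$ are independent, and each is a sum of $\ell$ independent samples with coefficient $i$ set to zero. Normalize the start as
$$M_0=\frac{zz'^T+z'z^T}{2ss'}=aa^T+M' .$$
For symmetric $B$,
$$\langle B,M'\rangle=\frac{a^TB\tilde z}{s}+\frac{a^TB\tilde z'}{s'}+\frac{\tilde z^TB\tilde z'}{ss'}. \tag{14}$$

*Condition (G1).* We have
$$\Gamma^tc(M_0)=\Gamma^{t+1}e_i+c(M')+(\Gamma^t-I)c(M') .$$
The first term is within $1/\lambda$ of $e_i$. The entries of the third are $\langle B_{b,t}-a_ba_b^T,M'\rangle\prec1/\lambda$, by (10), (14) and Lemma 5(a,b).

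For the second term, condition on the supports. Then $\langle a_b,\tilde z\rangle$ is a centered Gaussian of variance $O(K^2\ell/\theta)$. With probability at least $0.95$,
$$\max_b\frac{|\langle a_b,\tilde z\rangle|}{s}\le\frac{CK\sqrt{\ell\log n/\theta}}{\ell h}=\frac{CK}{\sqrt{\alpha\ell}}$$
for a universal $C$, and likewise for $\tilde z'$. For large $\ell$, taking $B=a_ba_b^T$ in (14) gives $\|c(M')\|_\infty\le\varepsilon/2$.

*Condition (G2).* The covariances of $\tilde z$ and $\tilde z'$ have bounded norm. So (14) gives $\mathbb E\langle B,M'\rangle^2\lesssim\|B\|_F^2/\kappa$. By (10) and Markov's inequality, with probability at least $0.9$,
$$\kappa\sum_{t\le T}\|\Gamma^tc(M')\|^2\lesssim Tm .$$
Since $\|\Gamma^{t+1}e_i\|\le2$, condition (G2) follows.

*Condition (G3).* By Lemma 5(a), $\|z\|\prec\sqrt n$ and $\|\bar A^Tz\|_\infty\prec\sqrt\kappa$, and likewise for $z'$. Fix $z,z'$ satisfying the corresponding high-probability bounds. For a fresh sample $y$, Lemma 5(a) gives $\langle z,y\rangle\prec R$ and $\langle z',y\rangle\prec R$. Each of $\langle M_0,Q\rangle$ and $\langle M_0,Q'\rangle$ is a sum of two products of such inner products, divided by $ss'\gtrsim\kappa$. ∎

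*Proof of Proposition 4.* Choose $\varepsilon$ to be a small multiple of $\delta/K^2$. The iteration is linear, so positive rescaling of a start does not change its candidate. By Lemmas 7 and 8 and (F4), each atom has a candidate within $\delta/10$ of it, up to sign.

It remains to analyze Step 3. For a unit vector $u$, put
$$F(u)=\langle uu^T,\mathcal L(uu^T)\rangle=\sum_b\langle a_b,u\rangle^4 .$$
Lemma 6, with $M=B=uu^T$ and $\sigma=\kappa$, shows that the test statistic differs from $F(u)$ by $\prec\sqrt{\kappa/q}\lesssim1/\lambda$. There are polynomially many candidates, so with high probability all these errors are $o(1)$. A candidate within $\delta/10$ of $\pm a_i$ has $F(u)\ge1-0.4\delta$, and is kept.

Conversely, let $u$ be kept, and let $I=\{b:\langle a_b,u\rangle^2\ge\delta/(2K^2)\}$. Since $\sum_b\langle a_b,u\rangle^2\le K^2$, the set $I$ has bounded size. Gershgorin's theorem then gives $\sum_{b\in I}\langle a_b,u\rangle^2\le1+o(1)$. Hence
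$$1-\delta-o(1)\le F(u)\le(1+o(1))\max_b\langle a_b,u\rangle^2+\delta/2 .$$
Some $b$ therefore has $\langle a_b,u\rangle^2\ge1-2\delta$, which puts $u$ within $3\sqrt\delta$ of $\pm a_b$.

Two kept vectors near the same atom have absolute inner product above $1/2$. Two near different atoms have absolute inner product below $1/2$. The maximal subset thus contains exactly one vector per atom. ∎

### 2.3 Proof of Theorem 1

The passage from approximate to exact recovery is the support-splitting argument of [10], with a general normalization. Fix a row $v$ of $X$, with index $i$ and support $S$. Let $\tilde X$ consist of the other rows, and let $\tilde X_{S^c}$ be its columns outside $S$. For $w\in\mathbb R^n$, let $\tilde w$ omit coordinate $i$.

**Lemma 9.** *Suppose that, for every $\tilde w\ne0$,*
$$\|\tilde X_{S^c}^T\tilde w\|_1+\langle\mathrm{sign}(v),\tilde X^T\tilde w\rangle>\tfrac13\|v\|_1\|\tilde w\| . \tag{15}$$
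*If $r(i)>0$ and $\|\tilde r\|\le r(i)/3$, then $e_i/r(i)$ is the unique minimizer of $\|X^Tw\|_1$ subject to $\langle r,w\rangle=1$.*

*Proof.* Bound the entries on $S$ from below by pairing them with $\mathrm{sign}(v)$. This gives
$$\|X^Tw\|_1\ge w(i)\|v\|_1+\langle\mathrm{sign}(v),\tilde X^T\tilde w\rangle+\|\tilde X_{S^c}^T\tilde w\|_1 .$$
The constraint implies $w(i)\ge1/r(i)-\|\tilde w\|/3$. If $\tilde w\neq0$, then (15) shows that the objective exceeds $\|v\|_1/r(i)$, which is its value at $e_i/r(i)$. ∎

**Lemma 10.** *Under the hypotheses of Theorem 1, with high probability (15) holds for every row.*

*Proof.* Let $\tilde x$ be a column of $\tilde X$, and let $J$ be its support. Put
$$\phi(\tilde w)=\mathbb E|\langle\tilde x,\tilde w\rangle|=\sqrt{2/(\pi\theta)}\ \mathbb E\|\tilde w_J\| .$$
Jensen's inequality gives $\mathbb E\|\tilde w_J\|\ge\theta\|\tilde w\|$. It also gives, after conditioning on each index lying in $J$,
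$$\mathbb E\|\tilde w_J\|\ge\mathbb E\frac{\|\tilde w_J\|_1}{\sqrt{|J|}}\ge\frac{\theta\|\tilde w\|_1}{\sqrt{1+\theta n}},$$
where the ratio is zero for empty $J$. Since $\theta n\ge1$,
$$\phi(\tilde w)\ge\sqrt{2\theta/\pi}\,\|\tilde w\|,\qquad \phi(\tilde w)\ge\|\tilde w\|_1/\sqrt{\pi n}. \tag{16}$$

With high probability, $|S^c|\ge0.45p$ and $\|v\|_1\le1.1p\sqrt{2\theta/\pi}$. Condition on such a $v$. By (F1), any signed sum of at most $p$ columns of $\tilde X$, with signs independent of $\tilde X$, has $\ell_\infty$ norm $\prec\sqrt p$. This bounds $\|\tilde X\,\mathrm{sign}(v)\|_\infty$ and also the right side of (F3).

With high probability, therefore, the left side of (15) is at least
$$0.45\,p\,\phi(\tilde w)-\sqrt p\,(\log n)^{O(1)}\|\tilde w\|_1$$
for all $\tilde w$ simultaneously. By (16) and $p\ge n\log^Cn$, this is at least $0.4\,p\sqrt{2\theta/\pi}\,\|\tilde w\|$. As $0.4>1.1/3$, we obtain (15). A union bound covers all rows. ∎

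*Proof of Theorem 1.* Divide the samples into $O(\log^2n)$ equal batches. Let $\widehat\Sigma=AGA^T$ be the empirical second moment of one batch, where $G$ is the corresponding matrix for $X$. By (F1), $\|G-I\|\prec\sqrt{n/q}$.

Replace $Y$ by $\widehat\Sigma^{-1/2}Y$. Its dictionary $A'=\widehat\Sigma^{-1/2}A$ is independent of the other batches and satisfies $A'^TA'=G^{-1}$. The associated $\Gamma$ is the entrywise square of $G^{-1}$. Bounding absolute row sums gives $\|\Gamma-I\|\lesssim\|G^{-1}-I\|$ with high probability. For large $C$, the matrix $A'$ is therefore admissible with $K=2$, and $\|A'^{-1}\|=1+o(1)$.

Apply Proposition 4 with $\alpha=1/3$ and $\delta=1/400$. For each returned $u$, solve (2) with all the whitened data. The substitution $w=A'^Tf$ turns (2) into the program of Lemma 9, with $r=A'^{-1}u$. Up to sign, $\|r-e_i\|\le1/4$ for the atom $i$ associated with $u$. Hence $\|\tilde r\|\le r(i)/3$.

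Lemmas 9 and 10 hold for all such $r$ at once, so the dependence of $r$ on the data is harmless. The $n$ programs return nonzero multiples of the $n$ rows of $X$. Since $G$ is invertible, $X$ has full row rank, and $A$ follows by solving $Y=AX$. ∎

### 2.4 Proof of Theorem 2

The matrix $\Gamma$ is nonnegative with row sums $\|A^Ta_i\|^2\le K^2$. Hence $\|\Gamma\|\le K^2$. Moreover,
$$\|(\Gamma-I)e_i\|^2=\sum_{b\ne i}\langle a_i,a_b\rangle^4\le K^2\mu^2 .$$
For $t\le T+1$, the identity $\Gamma^t-I=\sum_{j<t}\Gamma^j(\Gamma-I)$ gives
$$\|\Gamma^te_i-e_i\|\le(T+1)K^{2T+1}\mu\le n^{-\alpha+o(1)} .$$
Thus $A$ is admissible. Use $O(\log^2n)$ equal batches, and apply Proposition 4 with $\delta$ small in terms of $K$.

We refine each output $u$ by replacing it with the top eigenvector of $\widehat{\mathcal L}(uu^T)$, computed from a new batch. Suppose that $\|u-a_i\|=\rho\le3\sqrt\delta$, after a choice of sign. For $b\ne i$ we have $|\langle a_b,u\rangle|\le\mu+\rho$, so
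$$\big\|\mathcal L(uu^T)-\langle a_i,u\rangle^2a_ia_i^T\big\|\le K^2(\mu+\rho)^2 .$$
Lemma 6 with $\sigma=\kappa$ bounds the sampling error by $\prec\sqrt{n/q}$. By (F4) and the choice of $\delta$, the new distance is with high probability at most
$$\rho/2+O(\mu^2)+\sqrt{n/q}\,(\log n)^{O(1)} .$$
In particular it remains at most $3\sqrt\delta$. After $\lceil\log^2n\rceil$ refinements, the initial error is negligible. Since $q\gtrsim p/\log^2n$, this proves the stated bound. ∎

### 2.5 Proof of Theorem 3

Both claims use the dictionary $A=[u,\ I_n]$, where $u$ is a unit vector with $\|u\|_\infty\le n^{-1/3}$. It has $m=n+1$, norm $\sqrt2$, and coherence at most $n^{-1/3}$. Among estimates of its atoms to within $1/10$, the estimate of $\pm u$ is the only one with $\ell_\infty$ norm below $1/2$.

For the first claim, take $\Sigma_Z=I$. Draw $u$ uniformly from a set of $e^{\Omega(n)}$ vectors in $\{\pm n^{-1/2}\}^n$ that are more than $1/5$ apart, even up to sign. If $X$ is revealed, the samples reduce to $x_ju+g_j$. Their conditional mutual information with $u$ is at most $\sum_j\mathbb Ex_j^2/2=p/2$. Fano's inequality gives $p\gtrsim n$.

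For the second claim, add to each sample in (3) an independent vector of $n$ Bernoulli–Gaussian entries of density $\theta$. The result is exactly an instance of (1), with dictionary $[u,\ I_n]$ and noise covariance $I-uu^T$. A uniformly random $u$ satisfies $\|u\|_\infty\le n^{-1/3}$ with probability $1-o(1)$. Running the dictionary algorithm and selecting the output with small $\ell_\infty$ norm therefore recovers $\pm u$. ∎
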